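\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\ul}{\underline}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf\Large Algebro-geometric approximation and subpolynomial growth
for the two-component Camassa--Holm Dym hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every flow of the two-component Camassa--Holm Dym (CHD2) hierarchy
is globally well posed for all real data that are bounded with all derivatives and
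have density bounded away from zero. Each solution is a locally uniform limit of
algebro-geometric solutions, for which we give closed theta function formulas.
Each of its derivatives is $O(|t|^\varepsilon)$ for every $\varepsilon>0$,
uniformly in space. A reduction gives the same bound for the Korteweg--de Vries
equation with bounded smooth data, where the known bound for the $k$th derivative
was $O(|t|^{k+2+\varepsilon})$. For this reduction we show that the bound is
optimal: every prescribed subpolynomial rate is exceeded by some solution.\\
{\bf Key words:} two-component Camassa--Holm Dym, algebro-geometric solutions,
Weyl functions, non-decaying data, growth of solutions
\end{abstract}

\section{Introduction}

The two-component Camassa--Holm Dym (CHD2) system of Holm and Ivanov \cite{HI} is
\begin{equation}\label{1.1}
 \rho_t+\Big(\frac m{\rho^2}\Big)_x=0,\qquad
 m_t-\Big((1-\partial_x^2)\frac1\rho\Big)_x=0 .
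\end{equation}
Hou and Fan \cite{HF} embedded it in a hierarchy and, by the method of Gesztesy and
Holden \cite{GH}, represented the algebro-geometric solutions by theta functions.
Their theorem concerns data that satisfy a stationary equation. It presupposes the
solution and the nonspeciality of its divisors, and the velocity of these divisors
on the Jacobian contains the unknown. It also uses a constraint between $m$ and
$\rho$ that leaves only travelling waves of \eqref{1.1} (Remark \ref{r2.2}). For
the related two-component Camassa--Holm hierarchy, the real isospectral tori of
finite genus were described in \cite{EGHKT}. Whether finite-gap solutions of such
systems approximate general solutions is asked in \cite[Problem 43]{BKM}. For
several of them, finite jets of initial data can be matched \cite{QS}.

Bounded data without spectral assumptions have recently been treated for other
equations. Kotani's construction \cite{Ko} and Zhang's asymptotics \cite{Z1} give
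global solutions of the KdV hierarchy. Global flows for the NLS hierarchies are
constructed in \cite{KWXZ}, with finite-time bounds for cubic NLS that come from
compactness; see also \cite{Kl}. For the KdV equation with bounded smooth data,
Wang \cite{W} proved global well-posedness and
\begin{equation}\label{1.2}
 \|q(t)\|_{C^k}\le C(1+|t|)^{k+2+\varepsilon},
\end{equation}
which is the best growth bound we know for that problem.

Our main result, Theorem \ref{t6.2}, passes from finite genus to arbitrary real
bounded smooth data with $\inf\rho>0$. Every CHD2 flow then has a unique global
solution. This solution is a limit of explicit theta function solutions, and
\begin{equation}\label{1.3}
 \|m(t)\|_{C^k}+\|\rho(t)\|_{C^k}+\|1/\rho(t)\|_\infty\le C(1+|t|)^\varepsilon
 \quad\text{for all }k\in\mathbb N_0,\ \varepsilon>0 .
\end{equation}
As a consequence, the exponent $k+2+\varepsilon$ in \eqref{1.2} can be replaced by
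$\varepsilon$ (Theorem \ref{t7.1}). For KdV, and for the CHD2 flow that contains
it, no better rate holds for all data (Theorem \ref{t7.2}). We do not prove
optimality for the other flows, and we do not consider complex-valued solutions.

The modulus of the reflection coefficient formed from two Weyl functions is
conserved on the real axis; see \cite{Ry,Re} for the KdV and Toda flows. This alone
gives no bound, since it may equal $1$ almost everywhere. Slightly above the axis
it is small at high energy, but no longer conserved. The new step is to bound its
rate of change there by the imaginary part of a Herglotz function (Lemma
\ref{l5.3}). That bound can be integrated over the energy, and the trace formulas
then close the estimate.

Section 2 sets up the hierarchy. Section 3 treats Weyl functions and trace
formulas. Section 4 constructs the algebro-geometric potentials and approximates
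periodic ones. Section 5 proves uniqueness and the a priori bound. Section 6
contains the theta function formulas and the main theorem, and Section 7 the
reduction to KdV.

\section{The CHD2 hierarchy}

Here we recall the hierarchy of \cite{HF}, with $m$ and $\rho$ as independent
unknowns. Write $\|f\|_{C^k}=\sum_{j\le k}\|\partial^jf\|_{L^\infty(\R)}$.

\begin{hypothesis}\label{h2.1}
In the stationary case, $w=(m,\rho)$ belongs to the set $\cB$ of real smooth pairs
with $\rho>0$ and
\[
 N_k(w):=2+\|1/\rho\|_\infty+\|m\|_{C^k}+\|\rho\|_{C^k}<\infty,\qquad k\in\mathbb N_0 .
\]
In the time-dependent case, $w\in C^\infty(\R\times I)$ for an interval $I\ni0$,
$w(t)\in\cB$, and each $N_k(w(t))$ is bounded on compact subsets of $I$.
\end{hypothesis}

The word \emph{solution} always includes this hypothesis. A subset of $\cB$ is
\emph{bounded} if each $N_k$ is bounded on it. \emph{Local convergence} means
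locally uniform convergence of all derivatives. By the Arzel\`a--Ascoli theorem,
bounded sequences have subsequences that converge locally in $\cB$.

Put $Q=\frac14+zm-z^2\rho^2$ and
\[
 \mathcal E[F]=\tfrac14F_x^2-\tfrac12FF_{xx}+QF^2,\qquad
 \mathcal LF=2QF_x+Q_xF-\tfrac12F_{xxx},
\]
so that $\partial_x\mathcal E[F]=F\mathcal LF$. There is a unique formal series
$\widehat F=\sum_{l\ge0}\hat f_lz^{-l}$ with
\begin{equation}\label{2.1}
 \mathcal E[\widehat F]=-4z^2,\qquad \hat f_0=2/\rho .
\end{equation}
Indeed, for $l\ge1$ the coefficient of $z^{2-l}$ expresses $4\rho\hat f_l$ through
the preceding coefficients. Thus $\hat f_1=m/\rho^3$, and each $\hat f_l$ lies in
the algebra $\mathcal A$ of real polynomials in $1/\rho$, $\rho$, $m$ and their
$x$-derivatives.

Fix a real polynomial $p(z)$ of degree $r$. Its coefficients are the integration
constants of the flow. Write $p\widehat F=\sum_{l\ge0}\tilde f_lz^{r-l}$ and
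\begin{equation}\label{2.2}
 \widetilde F=\sum_{l=0}^r\tilde f_lz^{r-l},\qquad
 B=z\widetilde F=zp\widehat F-\tilde f_{r+1}+O(z^{-1}).
\end{equation}
The linear system for $\Psi=(\psi,\psi_x)^\top$,
\begin{equation}\label{2.3}
 \Psi_x=U\Psi,\quad \Psi_t=V\Psi,\qquad
 U=\begin{pmatrix}0&1\\Q&0\end{pmatrix},\quad
 V=\begin{pmatrix}-\frac12B_x&B\\QB-\frac12B_{xx}&\frac12B_x\end{pmatrix},
\end{equation}
is compatible if and only if $Q_t=\mathcal LB$. Since $\mathcal L(p\widehat F)=0$,
the polynomial $\mathcal L\widetilde F$ has degree at most one, and its coefficient
of $z$ is $2\rho(\rho\tilde f_{r+1})_x$. So the compatibility condition is
\begin{equation}\label{2.4}
 m_t=\tfrac12(\tilde f_r-\tilde f_{r,xx})_x,\qquad \rho_t=-(\rho\tilde f_{r+1})_x .
\end{equation}
This is the CHD2 hierarchy, and $p=1$ gives \eqref{1.1}. By the second equation,
each solution has a reciprocal variable $s$ (cf.\ \cite{CLZ}), defined by
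\begin{equation}\label{2.5}
 ds=\rho\,(dx-\tilde f_{r+1}\,dt),\qquad s(0,0)=0 .
\end{equation}
For fixed $t$, the map $x\mapsto s$ is a diffeomorphism of $\R$.

We record two identities. If $c$ is constant and $\phi=(c+\frac12F_x)/F$, then
\begin{equation}\label{2.6}
 \phi_x+\phi^2=Q-\big(\mathcal E[F]-c^2\big)/F^2 .
\end{equation}
Moreover, for any functions $F\ne0$ and $B$, with $W=\phi_x+\phi^2$,
\begin{equation}\label{2.7}
 F_t=BF_x-B_xF\quad\Longrightarrow\quad W_t=2WB_x+W_xB-\tfrac12B_{xxx}.
\end{equation}
To see this, note that the assumption gives $\phi_t=(B\phi-\frac12B_x)_x$, and
apply $\partial_x+2\phi$.

\begin{remark}\label{r2.2}
In \cite{HF} both $m=u-u_{xx}$ and $u\rho=-2$ are imposed. The second equation of
\eqref{1.1} then reads $m_t+\frac12m_x=0$, so bounded solutions depend only on
$x-t/2$. We impose no such relation.
\end{remark}

\section{The stationary CHD2 formalism}

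In this section $w\in\cB$ is fixed. We introduce its Weyl functions and show that
they control $N_k(w)$. A Herglotz function is an analytic map of the upper
half-plane $\C_+$ into itself. Set $\delta(w)=1/(16N_0(w))$ and
$\Omega(w)=(\C\setminus\R)\cup\{|z|<\delta(w)\}$.

\begin{lemma}\label{l3.1}
For $z\in\Omega(w)$, the equation $\psi_{xx}=Q\psi$ has nontrivial solutions
$\psi_\pm$ that are in $H^1$ near $\pm\infty$. They are unique up to factors, have
no zeros, and are linearly independent. The functions
$\phi_\pm(z,x)=\psi_{\pm,x}/\psi_\pm$ are analytic in $\Omega(w)$, with
$\phi_\pm(0,x)=\mp\frac12$. The functions $h_\pm=\pm\phi_\pm/z$ are Herglotz, and
\begin{equation}\label{3.1}
 \Im h_\pm(i,x)\ge\tfrac12,\qquad |h_\pm(i,x)|\le CN_0(w)^4 .
\end{equation}
If a bounded sequence converges locally to $w$, its functions $h_\pm$ converge
pointwise in $\C_+\times\R$ to those of $w$.
\end{lemma}

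\begin{proof}
On any interval let $\mathfrak a(\psi,\chi)=\int(\psi_x\bar\chi_x+Q\psi\bar\chi)$
and $\|\psi\|^2=\int(|\psi_x|^2+\frac14|\psi|^2)$. For $|z|<\delta(w)$ we have
$\Re Q\ge\frac18$. For nonreal $z$,
\begin{equation}\label{3.2}
 \Im\big(-\mathfrak a(\psi,\psi)/z\big)
 =\Im z\,\Big(|z|^{-2}\|\psi\|^2+\int\rho^2|\psi|^2\Big).
\end{equation}
So $\mathfrak a$ is coercive on $H^1$ for $z\in\Omega(w)$. The Lax--Milgram theorem
gives a unique solution in $H^1(x,\infty)$ with a prescribed value at $x$,
analytic in $z$. In particular, $\psi_+$ has no zeros. Coercivity on $H^1(\R)$
gives linear independence. At $z=0$ we have $\psi_\pm=e^{\mp x/2}$.

Normalize $\psi_+(x)=1$. Then $\mathfrak a(\psi_+,\chi)=-\phi_+(z,x)\bar\chi(x)$
for $\chi\in H^1(x,\infty)$. The choice $\chi=\psi_+$ and \eqref{3.2} show that
$h_+$ is Herglotz and $\Im h_+(i)\ge\|\psi_+\|^2\ge\frac12$. The choice
$\chi=e^{-(\cdot-x)/2}$ gives
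$|h_+(i)|\le CN_0^2\|\psi_+\|\le CN_0^2|h_+(i)|^{1/2}$.
For fixed $z\in\C_+$, the same argument bounds $\|\psi_+\|$ and $\phi_+$ along a
bounded sequence of potentials. Every limit of these $\psi_+$ is an $H^1$ solution
of the limiting equation, which proves the last assertion. The left half-line is
treated in the same way.
\end{proof}

For $z\in\C_+$ define
\begin{equation}\label{3.3}
 g=\frac{-1}{h_++h_-},\quad M=\frac{h_+h_--1}{h_++h_-},\quad
 R=\left|\frac{h_++\bar h_-}{h_++h_-}\right|,\quad \eta=\arg g-\frac\pi2 .
\end{equation}
The function $g=z/(\phi_--\phi_+)$ is Herglotz and analytic in $\Omega(w)$, with
$g(0)=0$ and $g'(0)=1$. The function $M$ is Herglotz because
\begin{equation}\label{3.4}
 \Im M=\frac{(1+|h_+|^2)\Im h_-+(1+|h_-|^2)\Im h_+}{|h_++h_-|^2}.
\end{equation}
We call $R$ the reflection coefficient. Since $|\eta|<\pi/2$ and
$|\sin\eta|=|\Re(h_++h_-)|/|h_++h_-|\le R$,
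\begin{equation}\label{3.5}
 |\eta|\le\tfrac\pi2R .
\end{equation}

The next lemma is the analog, for our spectral problem, of Zhang's asymptotics
near the real axis \cite{Z1}.

\begin{lemma}\label{l3.2}
Let $\nu\in\mathbb N$, $K=2\nu+2$, $F_K=\sum_{l\le K}\hat f_lz^{-l}$ and
$\phi^K_\pm=(\pm2iz+\frac12F_{K,x})/F_K$. There are $k=k(\nu)$ and $C$, depending
only on $\nu$ and a bound for $N_k(w)$, such that
\begin{equation}\label{3.6}
 |\phi_\pm-\phi_\pm^K|\le C|z|^{-\nu-1},\qquad R\le C\Im z
\end{equation}
whenever $x\in\R$, $|z|\ge C$ and $\Im z\ge|z|^{-\nu}$.
\end{lemma}

\begin{proof}
By \eqref{2.1} and \eqref{2.6},
\begin{equation}\label{3.7}
 \phi^K_{\pm,x}+(\phi_\pm^K)^2=Q-e_K,\qquad e_K=O(|z|^{1-K}).
\end{equation}
The functions $2z/F_K-\rho z$, $1/F_K$ and $F_{K,x}/(zF_K)$ are analytic and
bounded near $z=\infty$, uniformly in $x$, and real for real $z$. Their imaginary
parts are therefore $O(|z|^{-2}\Im z)$. In particular,
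$\Im(2z/F_K)\ge\frac12\rho\Im z$ for large $|z|$. So for $x'\ge x$,
\begin{equation}\label{3.8}
 \Big|\exp\int_x^{x'}\phi^K_+\Big|\le Ce^{-c(x'-x)\Im z},\qquad c=\tfrac12\inf\rho .
\end{equation}
Hence the operator
$(\mathcal Tf)(x)=-\int_x^\infty\exp(2\int_x^{x'}\phi_+^K)f(x')\,dx'$ has norm
$O(|z|^\nu)$ on $L^\infty(\R)$. For large $|z|$, the map
$v\mapsto\mathcal T(e_K-v^2)$ is a contraction of a ball of radius
$C|z|^{-\nu-1}$. Its fixed point satisfies $v_x+2\phi_+^Kv+v^2=e_K$, so
$\psi=\exp\int(\phi_+^K+v)$ solves $\psi_{xx}=Q\psi$. Since $|v|\le C|z|^{-1}\Im z$,
\eqref{3.8} shows that $\psi$ decays exponentially at $+\infty$. Thus
$\phi_+=\phi_+^K+v$. The proof for $\phi_-$ is symmetric. Finally,
$h_++h_-=2i\rho+O(1/z)$ and
\[
 h_++\bar h_-=-4\Im\frac1{F_K}+i\Im\frac{F_{K,x}}{zF_K}+O(|z|^{-\nu-2})=O(\Im z).
 \qedhere
\]
\end{proof}

It follows that $h_\pm(i\tau)\to i\rho$ as $\tau\to\infty$, and that along
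$z=i\tau$ there is a full asymptotic expansion
\begin{equation}\label{3.9}
 \log(g/i)\sim\log(\widehat F/4)=:\sum_{j\ge0}\ell_j(x)z^{-j}.
\end{equation}
We now estimate $w$ by trace formulas of the kind used in \cite{Cr,GS}. Let
$I_L=\{\lambda\in\R:L/2\le|\lambda|\le2L\}$. On the real axis, $\eta$ denotes the
boundary value.

\begin{lemma}\label{l3.3}
Let $k\in\mathbb N_0$, $0<\delta\le1$ and $\Lambda\ge1$. Suppose that for every $x$:
\begin{itemize}
\item[\rm(a)] $g(\cdot,x)$ extends analytically to $|z|<\delta$;
\item[\rm(b)] for each $L\ge2\Lambda$ there is $\tau_L\in[0,L^{-k-3}]$ with
$\int_{I_L}|\eta(\lambda+i\tau_L,x)|\,d\lambda\le L^{-k-3}$.
\end{itemize}
Then $N_k(w)\le C\Lambda^\beta$, where $\beta$ depends only on $k$, and $C$ only on
$k$ and $\delta$.
\end{lemma}

\begin{proof}
By (a), $g(z)=z\big(c+\int\frac{d\sigma(\lambda)}{\lambda(\lambda-z)}\big)$, where
$c\ge0$, $\sigma$ is a positive measure on $|\lambda|\ge\delta$, and
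$c+\int\lambda^{-2}d\sigma=1$. Hence $\delta^2/2\le\Im g(i)\le|g(i)|\le1$. The
exponential Herglotz representation is
\begin{equation}\label{3.10}
 \log\frac{g(z)}i=\log|g(i)|+\frac1\pi\int_\R
 \Big(\frac1{\lambda-z}-\frac\lambda{1+\lambda^2}\Big)\eta(\lambda)\,d\lambda .
\end{equation}

Let $\varphi\in C^2$ be supported in $I_1$, and let $P_\tau$ be the Poisson kernel.
The second difference of $\varphi$ with step $h$ has $L^1$ norm at most
$C\|\varphi\|_{C^2}\min(h^2,1)$. As $P_\tau$ is even and $P_\tau(h)\le\tau/h^2$, we
get $\|\varphi-P_\tau*\varphi\|_{L^1}\le C\tau\|\varphi\|_{C^2}$. By scaling, the
same bound holds with $\varphi(\cdot/L)$ on the left. Since
$\eta(\cdot+i\tau)=P_\tau*\eta$ and $|\eta|\le\pi/2$, assumption (b) yields
\begin{equation}\label{3.11}
 \Big|\int\varphi(\lambda/L)\eta(\lambda)\,d\lambda\Big|
 \le C\|\varphi\|_{C^2}L^{-k-3},\qquad L\ge2\Lambda .
\end{equation}

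Fix a smooth $\chi_0:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in
$[-2,2]$. Put $\chi(\lambda)=\chi_0(\lambda)-\chi_0(2\lambda)$. Let $\int^*$ denote
the integral summed piece by piece with the partition
$1=\chi_0(\lambda/\Lambda)+\sum_{L=2\Lambda,4\Lambda,\dots}\chi(\lambda/L)$.
In \eqref{3.10} take $z=i\tau$ and insert
\[
 \frac1{\lambda-z}=-\sum_{j=1}^{k+2}\frac{\lambda^{j-1}}{z^j}
 +z^{-k-3}\,\lambda^{k+2}\frac z{\lambda-z}.
\]
The functions $\lambda\mapsto z/(L\lambda-z)$ are bounded in $C^2(I_1)$, uniformly
in $L$ and $\tau$. By \eqref{3.11}, all the sums over $L$ converge, and the last
term contributes $O(\tau^{-k-3})$. Comparison with \eqref{3.9} gives the trace
formulas
\[
 \ell_0=\log|g(i)|-\frac1\pi\int^*\frac{\lambda\,\eta(\lambda)}{1+\lambda^2}\,d\lambda,
 \qquad
 \ell_j=-\frac1\pi\int^*\lambda^{j-1}\eta(\lambda)\,d\lambda\quad(1\le j\le k+2).
\]
We use $|\eta|\le\pi/2$ on the first piece and \eqref{3.11} on the others. This
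gives $|\ell_0|\le\log\Lambda+C$ and $|\ell_j|\le C\Lambda^j$ for all $x$.

Call a function of $x$ \emph{controlled} if its supremum norm is at most
$C\Lambda^\beta$, for some $C,\beta$ as in the statement. Let
$Y=\widehat F^{1/2}=\sum Y_lz^{-l}$. We have shown that
$Y_0^{\pm1},Y_1,\dots,Y_{k+2}$ are controlled. By \eqref{2.1},
\[
 Y_{xx}=QY+4z^2Y^{-3},\qquad \rho=2Y_0^{-2},\qquad m=2\rho^3Y_0Y_1 .
\]
So $Y_{l,xx}$ is a polynomial in $Y_0^{\pm1},Y_1,\dots,Y_{l+2}$. By Landau's
inequality $\|f'\|_\infty^2\le4\|f\|_\infty\|f''\|_\infty$, the function $Y_{l,x}$
is controlled for $l\le k$. Differentiating the formula for $Y_{l,xx}$, we find by
induction on $j$ that $\partial_x^jY_l$ is controlled for $l+j\le k+1$. The cases
$l=0,1$ prove the lemma.
\end{proof}

\section{Stationary algebro-geometric solutions of the CHD2 hierarchy}

We first construct the real potentials of finite genus from Dubrovin-type
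equations, following the scheme of \cite{GH,HF,EGHKT}. We then approximate periodic
potentials by closing gaps, as was done for Hill's equation in \cite{MO}.

Let $[a_j,b_j]$, $j=0,\dots,n$, be disjoint intervals with $a_j<b_j$ and
$a_0<0<b_0$. We call their interiors \emph{gaps}. Consider the curve of genus $n$
\[
 \mathcal K_n:\ y^2=-4\Pi(z),\qquad \Pi(z)=\prod_{j=0}^n(z-a_j)(z-b_j),
\]
and the branch $\sqrt\Pi\sim z^{n+1}$ at infinity. Over each $[a_j,b_j]$ lies a real
oval, on which $dz/y$ is smooth and nowhere zero. Let $\T$ be the product of the
ovals with $j=1,\dots,n$. For a point $(\hat\mu_1,\dots,\hat\mu_n)\in\T$, where
$\hat\mu_j=(\mu_j,y_j)$, put
\[
 F(z)=2\kappa\prod_{j=1}^n\Big(1-\frac z{\mu_j}\Big),\qquad\kappa^2=-4\Pi(0).
\]
The sign of $\kappa$ is chosen so that the leading coefficient $f_0$ of $F$ is
positive. The Dubrovin-type equations
\begin{equation}\label{4.1}
 \frac{\mu_{j,x}}{y_j}=-\frac2{F'(\mu_j)},\qquad j=1,\dots,n,
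\end{equation}
where the left side means $dz/y$ evaluated on $\hat\mu_{j,x}$, define a smooth
vector field $\partial_x$ on $\T$.

\begin{lemma}\label{l4.1}
Along each orbit of \eqref{4.1}, the functions
\begin{equation}\label{4.2}
 \rho=\frac1\kappa\prod_{j=1}^n(-\mu_j),\qquad
 m=\rho^2\Big(\sum_{j=0}^n(a_j+b_j)-2\sum_{j=1}^n\mu_j\Big)
\end{equation}
form an element of $\cB$, called a potential of $\T$. It satisfies
$\mathcal E[F]=-4\Pi$ and $\widehat F=zF/\sqrt\Pi$, and for $z\in\C_+$,
\begin{equation}\label{4.3}
 \phi_\pm=\frac{\pm2i\sqrt\Pi+\frac12F_x}F,\qquad g=\frac{izF}{4\sqrt\Pi},\qquad
 h_+-h_-=\frac{F_x}{zF}.
\end{equation}
\end{lemma}

\begin{proof}
Let $G=\frac12F_x$. Then $G(0)=0$ and, by \eqref{4.1}, $G(\mu_j)=y_j$. So
$H=(-4\Pi-G^2)/F$ is a polynomial of degree $n+2$. Differentiating
$G^2+FH=-4\Pi$ gives $2G(G_x+H)+FH_x=0$. Hence $G_x+H$ vanishes at $\mu_j$ when
$y_j\ne0$, and by continuity on all of $\T$. Thus $Q:=(G_x+H)/F$ is a real
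quadratic polynomial with coefficients smooth on $\T$, and $\mathcal E[F]=-4\Pi$.

This identity shows that $Q(0)=\frac14$ and that $Q$ has leading coefficient
$-4/f_0^2$. So $Q$ comes from a pair $(m,\rho)$ with $\rho=2/f_0$, which lies in
$\cB$ because $\T$ is compact. Uniqueness in \eqref{2.1} gives
$\widehat F=zF/\sqrt\Pi$, and the first two coefficients give \eqref{4.2}.
By \eqref{2.6}, the first formula in \eqref{4.3} defines solutions of
$\phi_x+\phi^2=Q$. At $z=i\tau$ they equal $\mp\rho\tau+O(1)$, so they coincide
with $\phi_\pm$ for large $\tau$, and then on $\C_+$ by analyticity.
\end{proof}

Let $\sigma_\pm$ be the measures in the Herglotz representations of $h_\pm$, and put
$\mu_0=0$. On the real axis, $g$ is purely imaginary outside the gaps. In each gap
it is real and analytic, hence increasing. Therefore, almost everywhere,
\begin{equation}\label{4.4}
 \eta=\tfrac\pi2\ \text{on }(a_j,\mu_j),\qquad
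 \eta=-\tfrac\pi2\ \text{on }(\mu_j,b_j),\qquad\eta=0\ \text{elsewhere}.
\end{equation}
The poles of $h_+-h_-$ are the points $\mu_j\in(a_j,b_j)$ with $j\ge1$, and there
$g^2(h_+-h_-)^2=1$. Hence
\begin{equation}\label{4.5}
 \sigma_+-\sigma_-=\sum_{j\ge1,\ a_j<\mu_j<b_j}
 \frac{\varsigma_j}{g'(\mu_j)}\,\delta_{\mu_j},\qquad\varsigma_j=\pm1 .
\end{equation}
Changing the sign of $y_j$ changes $\varsigma_j$, so all choices of $\mu_j$ and
$\varsigma_j$ occur on $\T$.

\begin{theorem}\label{t4.2}
Let $w\in\cB$ be periodic. There are tori $\T_n$ whose potentials, taken all
together, form a bounded subset of $\cB$. Moreover, there are potentials $w_n$ of
$\T_n$ such that every local limit point of $(w_n)$ has the same functions
$\phi_\pm(\cdot,0)$ as $w$.
\end{theorem}

\begin{proof}
Let $X$ be a period, $(T_{ij}(z))$ the monodromy matrix of $\Psi_x=U\Psi$ over
$[0,X]$, and $\Delta=\frac12(T_{11}+T_{22})$. For $z\in\Omega(w)$, the $\psi_\pm$
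are Floquet solutions that decay in one direction, so $\Delta(z)\notin[-1,1]$.
Also $T_{12}(z)\ne0$ by coercivity. The numbers $\phi_\pm(z,0)$ are the roots of
$T_{12}\phi^2+(T_{11}-T_{22})\phi-T_{21}$. So at $x=0$,
\begin{equation}\label{4.6}
 g^2=\frac{z^2T_{12}^2}{4(\Delta^2-1)},\qquad h_+-h_-=\frac{T_{22}-T_{11}}{zT_{12}} .
\end{equation}

The components $(a_j,b_j)$ of $\mathcal G=\{\lambda\in\R:|\Delta(\lambda)|>1\}$ form
a locally finite family. We number them so that $0\in(a_0,b_0)$. Their closures are
disjoint: near a common endpoint, the open map $\Delta$ would take values in
$(-1,1)$ at nonreal points.

For large real $z$, \eqref{3.7} shows that $\psi_{xx}=(Q-e_K)\psi$ has the solutions
$F_K^{1/2}\exp(\pm i\int_0^x2z/F_K)$. Its propagator on $[0,X]$ is thus uniformly
bounded in the norm $|z\psi|+|\psi_x|$. Variation of constants gives
$\Delta=\cos\zeta+O(|z|^{-K})$, where $\zeta(z)=\int_0^X2z/F_K\,dx$ and
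$\zeta'(z)\to\int_0^X\rho\,dx>0$. On $\mathcal G\cap I_L$, the distance from $\zeta$
to $\pi\mathbb Z$ is therefore $O(L^{-K/2})$. Hence
\begin{equation}\label{4.7}
 |\mathcal G\cap I_L|=O(L^{1-K/2})\quad\text{for arbitrarily large }K .
\end{equation}
In particular, all the intervals $(a_j,b_j)$ are bounded.

By \eqref{4.6}, $g$ is real and analytic on $\mathcal G$, and purely imaginary
almost everywhere else on $\R$. So \eqref{4.4} holds for $w$, with some
$\mu_j\in[a_j,b_j]$ and $\mu_0=0$.

We claim that \eqref{4.5} holds too. As $h_+-h_-$ is real and meromorphic,
$\sigma_+-\sigma_-$ is a sum of point masses, each located at an atom $\lambda$ of
$\sigma_++\sigma_-$. At such an atom, $g^2\sim c(z-\lambda)^2$ with $c>0$. Hence
$\Delta^2>1$ on both sides of $\lambda$, so $\lambda=\mu_j\in(a_j,b_j)$ for some
$j$, and the atom has mass $1/g'(\mu_j)$. At $\mu_0$, both $\sigma_\pm$ have mass
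$\frac12$. At any other $\mu_j\in(a_j,b_j)$ we have $T_{12}=0$, so
$(T_{22}-T_{11})^2=4(\Delta^2-1)$ and $g^2(h_+-h_-)^2=1$. This proves the claim.

Let $\T_n$ be the torus built from the gaps with $j\le n$ (all gaps, if there are
fewer). Let $w_n$ be its potential with the same $\mu_j,\varsigma_j$ at $x=0$ as
$w$. By \eqref{4.3}, \eqref{4.4} and \eqref{4.7}, for each $k$ Lemma \ref{l3.3}
applies to all potentials of all $\T_n$, with $\tau_L=0$ and common $\delta$ and
$\Lambda$. This proves boundedness.

Let $g_n$ belong to $w_n$. At $x=0$, \eqref{3.10} and $g'(0)=g_n'(0)=1$ give
\[
 \frac{g(z)}{g_n(z)}=\exp\Big(\frac1\pi\sum_{j>n}\int_{a_j}^{b_j}
 \Big(\frac1{\lambda-z}-\frac1\lambda\Big)\eta(\lambda)\,d\lambda\Big)\longrightarrow1
\]
uniformly on compact subsets of $\C$. So $g_n'(\mu_j)\to g'(\mu_j)$ for
$\mu_j\in(a_j,b_j)$, and the measures \eqref{4.5} of $w_n$ converge vaguely to that
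of $w$. Now let $h^*_\pm$ belong to a local limit point. Pointwise convergence of
Herglotz functions implies vague convergence of their measures. By Lemma
\ref{l3.1}, the sum and the difference of the measures of $h^*_\pm$ therefore agree
with those for $h_\pm$. Thus $h_\pm^*-h_\pm$ are real affine functions. They have
purely imaginary limits at $i\infty$, so they vanish.
\end{proof}

\section{The time-dependent CHD2 formalism}

We now study an arbitrary solution $w$ of \eqref{2.4}, with no assumption on its
spectrum. Let $\Phi(z,x,t)$ be the fundamental matrix of \eqref{2.3} that equals
the identity at $(x,t)=(0,0)$. It is entire of finite order in $z$, real for real
$z$, and has determinant $1$. For $z\in\Omega(w(0))$, let
$\Psi_\pm=\Phi\,(1,\phi_\pm(z,0,0))^\top$, with first components $\psi_\pm$.

\begin{lemma}\label{l5.1}
For nonreal $z$, the functions $\phi_\pm$ of $w(t)$ equal $\psi_{\pm,x}/\psi_\pm$,
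and
\begin{equation}\label{5.1}
 \phi_{\pm,t}=QB-\tfrac12B_{xx}+B_x\phi_\pm-B\phi_\pm^2 .
\end{equation}
For all $(x,t)$, the function $g(\cdot,x,t)$ is analytic in $|z|<\delta(w(0))$.
\end{lemma}

\begin{proof}
For fixed $z$, the matrix $V$ is bounded uniformly in $x$ on compact time
intervals. Gronwall's inequality gives $|\Psi_\pm(x,t)|\le C|\Psi_\pm(x,0)|$ there.
So $\psi_\pm(\cdot,t)$ is in $H^1$ near $\pm\infty$, and \eqref{5.1} follows from
\eqref{2.3}. The Wronskian of $\psi_\pm$ is constant, so
$g(z,x,t)=g(z,0,0)\psi_+\psi_-$, which is analytic in $\Omega(w(0))$.
\end{proof}

Uniqueness follows by comparing transfer matrices on the two Weyl directions. An
argument of this kind is used for the NLS hierarchy in \cite{Z2}.

\begin{lemma}\label{l5.2}
Two solutions on $\R\times I$ with the same functions $\phi_\pm(\cdot,0,0)$
coincide. Likewise, two elements of $\cB$ with the same $\phi_\pm(\cdot,0)$
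coincide.
\end{lemma}

\begin{proof}
We have $d\log\psi_\pm=\phi_\pm dx+(B\phi_\pm-\frac12B_x)\,dt$. By \eqref{2.2} and
Lemma \ref{l3.2} with $\nu>r$, on each ray in $\C_+$,
\[
 \phi_\pm=\pm i\rho z+O(1),\qquad
 B\phi_\pm-\tfrac12B_x=\pm i\big(2z^2p(z)-z\rho\tilde f_{r+1}\big)+O(1),
\]
locally uniformly in $(x,t)$. Hence
$\log\psi_\pm=\pm i\big(zs(x,t)+2z^2p(z)t\big)+O(1)$.

Distinguish the two solutions by superscripts. Given $(x_1,t)$, choose $x_2$ with
$s^{(2)}(x_2,t)=s^{(1)}(x_1,t)$. Put
$S(z)=\Phi^{(2)}(z,x_2,t)\Phi^{(1)}(z,x_1,t)^{-1}$. This matrix maps
$\Psi^{(1)}_\pm(x_1,t)$ to $\Psi_\pm^{(2)}(x_2,t)$. So on each ray in $\C_+$,
\[
 S_{11}+S_{12}\,\phi_\pm^{(1)}(x_1,t)
 =\frac{\psi^{(2)}_\pm(x_2,t)}{\psi^{(1)}_\pm(x_1,t)}=O(1).
\]
Thus $S_{12}=O(1/z)$ and $S_{11}=O(1)$ on these rays, and by symmetry on all nonreal
rays. Both functions are entire of finite order. By the Phragm\'en--Lindel\"of and
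Liouville theorems, $S_{12}\equiv0$ and $S_{11}$ is constant.

At $z=0$ we have $V=0$ and $S(0)=\exp((x_2-x_1)U(0))$, so
$S_{12}(0)=2\sinh\frac{x_2-x_1}2$. Hence $x_2=x_1$ and $S_{11}\equiv1$. Therefore
$\psi_+^{(1)}=\psi_+^{(2)}$ everywhere, and $Q=\psi_{+,xx}/\psi_+$ is the same for
both solutions. For the second assertion, use this argument at $t=0$ only.
\end{proof}

By \eqref{5.1}, the functions $v=\phi_\pm/z$ solve
$v_t=\alpha_0+\alpha_1v+\alpha_2v^2$, where
\[
 \alpha_0=Q\widetilde F-\tfrac12\widetilde F_{xx},\qquad
 \alpha_1=z\widetilde F_x,\qquad\alpha_2=-z^2\widetilde F .
\]
These are polynomials in $z$ of degree at most $r+2$ with coefficients in
$\mathcal A$.

\begin{lemma}\label{l5.3}
For fixed $z\in\C_+$ and $x$, the reflection coefficient is locally Lipschitz in
$t$, and for almost every $t$,
\begin{equation}\label{5.2}
 |R_t|\le2\big(|\Im\alpha_0|+|\Im\alpha_1|+|\Im\alpha_2|\big)\,\Im M .
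\end{equation}
\end{lemma}

\begin{proof}
Let $d$ be the distance between $v_1=h_+$ and $v_2=-\bar h_-$ in the hyperbolic
metric $|dv|/\Im v$ of $\C_+$. Then
\[
 R=\tanh\frac d2,\qquad 1-R^2=\frac{4\Im h_+\Im h_-}{|h_++h_-|^2}.
\]
The points $v_1$ and $v_2$ move with the vector fields
$\sum(\Re\alpha_j)v^j\pm i\sum(\Im\alpha_j)v^j$, respectively. The common first
part is an infinitesimal isometry of $\C_+$ and does not change $d$. Hence
\[
 |d_t|\le\sum_j|\Im\alpha_j|\,
 \Big(\frac{1+|h_+|^2}{\Im h_+}+\frac{1+|h_-|^2}{\Im h_-}\Big).
\]
Multiply by $\frac12(1-R^2)$ and use \eqref{3.4}.
\end{proof}

\begin{theorem}\label{t5.4}
For all $k\in\mathbb N_0$ and $\varepsilon>0$ there is $k'=k'(r,k,\varepsilon)$
such that every solution of \eqref{2.4} satisfies
\begin{equation}\label{5.3}
 N_k(w(t))\le C(1+|t|)^\varepsilon,\qquad t\in I,
\end{equation}
where $C$ depends only on $p$, $k$, $\varepsilon$ and a bound for $N_{k'}(w(0))$.
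\end{theorem}

\begin{proof}
Increase $k$ so that the $\alpha_j$ involve at most $k$ derivatives of $w$. Fix
$T\in I$. Let $t$ range between $0$ and $T$, and let $A$ be the supremum of
$N_k(w(t))$ over this range. It is finite by Hypothesis \ref{h2.1}.

Take $\gamma\in\mathbb N$, to be chosen below, and put $\nu=r+k+6+\gamma$ and
$\tau_L=(L/2)^{-\nu}$. Constants $C$ may depend on $p,k,\gamma$ and a bound for one
norm of $w(0)$, but not on $x$, $T$, $A$ or $L$. Let $L\ge C$ and
$z=\lambda+i\tau_L$ with $\lambda\in I_L$. Lemma \ref{l3.2}, applied to $w(0)$, gives
$R(z,x,0)\le C\tau_L$. Since the $\alpha_j$ are real polynomials,
\[
 \sum_j|\Im\alpha_j(z)|\le CA^aL^{r+1}\tau_L,
\]
where $a$ depends only on $r$.

A positive harmonic function dominates the Poisson integral of its boundary values.
Apply this to $\Im M(\cdot+i\tau_L)$ at the point $i$. With Harnack's inequality and
\eqref{3.1}, we get
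\[
 \int_{I_L}\Im M(\lambda+i\tau_L,x,t)\,d\lambda
 \le CL^2\,\Im M(i+i\tau_L,x,t)\le CL^2A^8 .
\]
Now integrate \eqref{5.2} in $\lambda$ and $t$, and use \eqref{3.5}:
\[
 \int_{I_L}|\eta(\lambda+i\tau_L,x,t)|\,d\lambda
 \le C\big(L+|T|A^{a+8}L^{r+3}\big)\tau_L
 \le C(1+|T|)A^{a+8}L^{-\gamma}\,L^{-k-3}.
\]
So $w(t)$ satisfies condition (b) of Lemma \ref{l3.3} with
$\Lambda=C\big((1+|T|)A^{a+8}\big)^{1/\gamma}$. By Lemma \ref{l5.1}, it satisfies
(a) with $\delta=\delta(w(0))$. Consequently,
\[
 A\le C\big((1+|T|)A^{a+8}\big)^{\beta/\gamma}.
\]
Neither $a$ nor $\beta$ depends on $\gamma$. Choosing
$\gamma\ge2\beta\max(a+8,1/\varepsilon)$ gives
$A\le C(1+|T|)^{\varepsilon/2}A^{1/2}$, which proves \eqref{5.3}.
\end{proof}

\section{Time-dependent algebro-geometric solutions and their limits}

We return to the torus $\T$ of Section 4. For $n=0$, its potential is constant and
solves every flow. So let $n\ge1$. By Lemma \ref{l4.1}, the coefficients of $B$ are
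smooth functions on $\T$. We define a second vector field $\partial_t$ by
\begin{equation}\label{6.1}
 \frac{\mu_{j,t}}{y_j}=-\frac{2B(\mu_j)}{F'(\mu_j)},\qquad j=1,\dots,n .
\end{equation}
As for the Camassa--Holm equation \cite{AF,GH,KK}, an integral of the third kind
will supply the variable $x$.

Let $P_\pm=(0,\pm\kappa)$. Choose a canonical homology basis of $\mathcal K_n$ that
avoids these points. Let $\theta$ be the Riemann theta function, $\ul A$ the Abel map
and $\ul\Xi$ the vector of Riemann constants. Write the vector of normalized
holomorphic differentials, and the normalized differential of the third kind with
residues $\pm1$ at $P_\pm$, as
\[
 \ul\omega=\sum_{k=0}^{n-1}\ul c_k\frac{z^kdz}y,\qquad
 \omega^{(3)}=\Big(\frac\kappa z+\sum_{k=0}^{n-1}d_kz^k\Big)\frac{dz}y .
\]
Let $v_k$ be the coefficient of $z^{-1}$ in the expansion of
$-2z^{k+2}p(z)/\sqrt{\Pi(z)}$ at infinity. Set
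\[
 \ul V_p=\sum_{k=0}^{n-1}v_k\ul c_k,\qquad
 \gamma_p=\kappa v_{-1}+\sum_{k=0}^{n-1}v_kd_k,\qquad
 \Theta(\ul\alpha)=\log\frac{\theta(\ul\Xi-\ul A(P_+)+\ul\alpha)}
 {\theta(\ul\Xi-\ul A(P_-)+\ul\alpha)} .
\]
Here $\ul A(P_\pm)$ are computed in the surface cut along the homology basis.

\begin{theorem}\label{t6.1}
The fields \eqref{4.1} and \eqref{6.1} commute. For every initial point of $\T$,
formula \eqref{4.2} defines a solution of \eqref{2.4} on $\R^2$ that is
quasi-periodic in $(x,t)$. Let $\ul\alpha_0=\sum_j\ul A(\hat\mu_j(0,0))$ and
$\ul\alpha=\ul\alpha_0-s\,\ul c_{n-1}+t\,\ul V_p$. Then for all $(s,t)\in\R^2$,
\begin{equation}\label{6.2}
\begin{aligned}
 x&=d_{n-1}s-\gamma_pt+\Theta(\ul\alpha)-\Theta(\ul\alpha_0),\\
 1/\rho&=d_{n-1}-\ul c_{n-1}\cdot\nabla\Theta(\ul\alpha),\qquad
 m=\rho^3\big(\ul V_1\cdot\nabla\Theta(\ul\alpha)-\gamma_1\big).
\end{aligned}
\end{equation}
The theta functions here do not vanish, the logarithm is continued along the orbit,
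and the subscript in $\ul V_1,\gamma_1$ means $p=1$.
\end{theorem}

\begin{proof}
Consider the closed forms $\vartheta_k=\sum_j\mu_j^k\,d\mu_j/y_j$ on $\T$, for
$-1\le k\le n-1$. By \eqref{2.2} and Lemma \ref{l4.1},
\begin{equation}\label{6.3}
 \frac BF=\frac{z^2p}{\sqrt\Pi}-\frac{\rho\tilde f_{r+1}}2z^{-n}+O(z^{-n-1}).
\end{equation}
Apply the residue theorem to $z^k/F$ and $z^kB/F$, using $F(0)=2\kappa$ and
$B(0)=0$. This gives
\begin{equation}\label{6.4}
 \vartheta_k(\partial_x)=\frac{\delta_{k,-1}}\kappa-\rho\,\delta_{k,n-1},\qquad
 \vartheta_k(\partial_t)=v_k+\rho\tilde f_{r+1}\,\delta_{k,n-1}.
\end{equation}
The $\mu_j$ are distinct and nonzero, so $\vartheta_{-1},\dots,\vartheta_{n-2}$ form
a coframe by Vandermonde's determinant. Their integrals identify the compact
manifold $\T$ with $\R^n$ modulo a lattice. By \eqref{6.4}, both fields are constant
in these coordinates. So they commute, and the motion is quasi-periodic.

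By \eqref{6.3}, the polynomial $BF_x-B_xF=-F^2(B/F)_x$ has degree at most $n$. It
agrees with $F_t$ at $z=0,\mu_1,\dots,\mu_n$, and hence everywhere. Now \eqref{2.7}
and \eqref{4.3} give $Q_t=\mathcal LB$, which is \eqref{2.4}.

Along the solution, \eqref{2.5} and \eqref{6.4} give
$\vartheta_k=v_k\,dt-\delta_{k,n-1}\,ds+\delta_{k,-1}\,dx/\kappa$. Hence
\[
 \sum_j\ul A(\hat\mu_j)=\ul\alpha,\qquad
 \sum_j\omega^{(3)}(\hat\mu_j)=dx-d_{n-1}\,ds+\gamma_p\,dt .
\]
The divisor $\sum\hat\mu_j$ is nonspecial, because the $\mu_j$ are distinct, and it
does not contain $P_\pm$. By Riemann's vanishing theorem, both theta functions in
$\Theta(\ul\alpha)$ are nonzero. Riemann's formula for integrals of the third kind
(see \cite{Fay}) states that $\sum_j\omega^{(3)}(\hat\mu_j)=d\Theta(\ul\alpha)$ on
such divisors. This proves the formula for $x$.

Comparing it with $dx=ds/\rho+\tilde f_{r+1}dt$ gives the formula for $\rho$, and
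also $\tilde f_{r+1}=\ul V_p\cdot\nabla\Theta-\gamma_p$. The last identity holds at
every point of $\T$ and for every $p$. For $p=1$, its left side is $m/\rho^3$.
\end{proof}

We call these solutions, together with the constant ones, \emph{algebro-geometric}.
We can now prove the main theorem.

\begin{theorem}\label{t6.2}
Let $p$ be a real polynomial and $w^0\in\cB$.
\begin{itemize}
\item[\rm(i)] Equation \eqref{2.4} has a unique solution $w$ on $\R^2$ with
$w(0)=w^0$.
\item[\rm(ii)] The bound \eqref{5.3} holds for all $k\in\mathbb N_0$,
$\varepsilon>0$ and $t\in\R$. If $w^0$ is periodic, then
$\sup_tN_k(w(t))<\infty$ for all $k$.
\item[\rm(iii)] There are algebro-geometric solutions that converge to $w$ locally
on $\R^2$.
\item[\rm(iv)] If a bounded sequence of data converges locally to $w^0$, the
solutions converge locally to $w$. If the data converge in every norm
$\|\cdot\|_{C^k}$, so do the solutions, uniformly on compact time intervals.
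\end{itemize}
\end{theorem}

\begin{proof}
Uniqueness is Lemma \ref{l5.2}. For existence we use the following compactness
property. Suppose that a sequence of solutions is bounded in $\cB$, uniformly on
each compact time interval. Then \eqref{2.4} bounds all mixed derivatives, so a
subsequence converges locally on $\R^2$ to a solution.

First let $w^0$ be periodic. Take $\T_n$ and $w_n$ from Theorem \ref{t4.2}, and
evolve $w_n$ by Theorem \ref{t6.1}. At all times these solutions are potentials of
$\T_n$, so they lie in one bounded subset of $\cB$. A subsequence converges to a
solution that is bounded in $\cB$ uniformly in $t$. Its initial value has the same
$\phi_\pm(\cdot,0)$ as $w^0$, and so equals $w^0$ by Lemma \ref{l5.2}.

For general $w^0$, take $\chi_0$ as in Section 3 and $L\ge1$. Let $w_L^0$ be the
$8L$-periodic pair that equals
\[
 \chi_0(x/L)\,w^0(x)+\big(1-\chi_0(x/L)\big)(0,1)\qquad\text{on }[-4L,4L].
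\]
These pairs are bounded in $\cB$ and converge locally to $w^0$. Theorem \ref{t5.4}
bounds their solutions independently of $L$. A subsequence therefore converges to a
solution with datum $w^0$. This proves (i), and (ii) follows from Theorem
\ref{t5.4}. Local convergence is metrizable, so a diagonal choice gives (iii).

The first statement of (iv) follows from Theorem \ref{t5.4}, compactness and
uniqueness. Suppose the second fails for data $w^0_n$, at points $(x_n,t_n)$ with
$t_n$ bounded. Along a subsequence, $w_n^0(\cdot+x_n)$ and $w^0(\cdot+x_n)$ have the
same local limit. By the first statement, so do their solutions, which is a
contradiction.
\end{proof}

\section{Reduction to KdV and optimality of the growth bound}

Let $C_b^\infty$ be the space of real functions with all norms $\|\cdot\|_{C^k}$
finite. We apply Theorem \ref{t6.2} to
\begin{equation}\label{7.1}
 q_t=6qq_s-q_{sss},\qquad q(\cdot,0)=q^0\in C_b^\infty .
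\end{equation}
By Chapouto, Killip and Vi\c san \cite{CKV}, two bounded, weak-$*$ continuous
distributional solutions on a finite time interval with the same datum coincide. So
the solution below is the one constructed in \cite{W}. In the proof, $\rho$ is a
diagonal Green's function of $-\partial_s^2+q$, a variable also used in \cite{KV}.

\begin{theorem}\label{t7.1}
For all $k\in\mathbb N_0$ and $\varepsilon>0$ there is $k'$ such that the global
smooth solution of \eqref{7.1} satisfies
\[
 \|q(t)\|_{C^k}\le C(1+|t|)^\varepsilon,\qquad t\in\R,
\]
where $C$ depends only on $k$, $\varepsilon$ and a bound for $\|q^0\|_{C^{k'}}$.
\end{theorem}

\begin{proof}
By the symmetry $q\mapsto q(s+6ct,t)+c$, we may assume $q^0\ge1$. For the equation
$u_s+u^2=q^0$, the interval $[1,\|q^0\|_\infty^{1/2}]$ is forward invariant, and its
negative is backward invariant. So there are solutions $u_\pm$ on $\R$ with
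$1\le\mp u_\pm\le\|q^0\|_\infty^{1/2}$, and the equation bounds their derivatives.
Put $\rho^0=1/(u_--u_+)$. Then $u_-=(1+\rho_s^0)/(2\rho^0)$. In the variable
$x=\int_0^sds/\rho^0$, the pair $(0,\rho^0)$ belongs to $\cB$, with $N_j$ bounded in
terms of $\|q^0\|_{C^j}$.

Solve \eqref{2.4} with this datum and $p=2z$. By \eqref{2.1},
$\hat f_l(-m,\rho)=(-1)^l\hat f_l(m,\rho)$. So $(-m,\rho)$ is also a solution, and
uniqueness gives $m\equiv0$.

Pass to the variables $(s,t)$ of \eqref{2.5}, and put $q=\rho\hat f_2$. The
coefficient of $z^0$ in \eqref{2.1} gives
\[
 q=\frac{1-\rho_s^2+2\rho\rho_{ss}}{4\rho^2}=u_s+u^2,\qquad u=\frac{1+\rho_s}{2\rho}.
\]
In particular, $q(\cdot,0)=q^0$. Since $\rho\tilde f_2=2q$, the second equation of
\eqref{2.4} becomes $\rho_t=2q\rho_s-2q_s\rho$. Now \eqref{2.7}, with $(F,B,x)$
replaced by $(\rho,2q,s)$, gives \eqref{7.1}. Finally,
$\partial_s^jq=(\rho^{-1}\partial_x)^j(\rho\hat f_2)$ lies in $\mathcal A$ and is
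bounded by a fixed power of $N_{j+2}(w(t))$. The claim follows from \eqref{5.3} with
a smaller $\varepsilon$.
\end{proof}

For the lower bound we use the equation $v_t=6v^2v_s-v_{sss}$ with a real Schwartz
datum. Classically, its solution remains Schwartz, and the conservation laws bound
each Sobolev norm uniformly in time. If $\|v(0)\|_{H^1}+\|sv(0)\|_{L^2}$ is small,
then $\|v(t)\|_\infty\le C|t|^{-1/3}$ for $|t|\ge1$ \cite{HG}. Interpolation gives
$\|v(t)\|_{C^k}\le C_k|t|^{-1/4}$ for $|t|\ge1$. For a suitable small datum, the
Miura transform $u=v_s+v^2$ is thus a solution of KdV, Schwartz in $s$, with
\begin{equation}\label{7.2}
 u(0,0)\ne0,\qquad\|u(t)\|_{C^k}\le C_k|t|^{-1/4}\quad(|t|\ge1,\ k\in\mathbb N_0).
\end{equation}

\begin{theorem}\label{t7.2}
Let $\Gamma:[0,\infty)\to[1,\infty)$ satisfy $\Gamma(t)=O(t^\varepsilon)$ as
$t\to\infty$, for every $\varepsilon>0$. Then there are a solution $q$ of
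\eqref{7.1} and a solution $w$ of \eqref{2.4} with $p=2z$ such that
\[
 \limsup_{t\to\infty}\frac{\|q(t)\|_\infty}{\Gamma(t)}=\infty,\qquad
 \limsup_{t\to\infty}\frac{N_2(w(t))}{\Gamma(t)}=\infty .
\]
\end{theorem}

\begin{proof}
For $n\ge1$ consider the KdV solutions
\[
 u_n(s,t)=\lambda_n^2\,u\big(\lambda_ns,\lambda_n^3(t-t_n)\big),\qquad
 t_n=\lambda_n^{4n+9}.
\]
By \eqref{7.2}, $\|u_n(\cdot,0)\|_{C^n}\le C_n/\lambda_n$, while
$|u_n(0,t_n)|=\lambda_n^2|u(0,0)|$. Choose $\lambda_n\ge n$ so large that
\[
 \|u_n(\cdot,0)\|_{C^n}\le2^{-n},\qquad|u_n(0,t_n)|\ge n\Gamma(t_n)+1 .
\]

Let $\mathcal S$ be the set of $f\in C_b^\infty$ with
$\|f\|_{C^k}\le\sum_n\|u_n(\cdot,0)\|_{C^k}$ for all $k$. Each of these sums is
finite. Denote by $q_f$ the solution with datum $f$. By Theorem \ref{t7.1},
compactness and uniqueness, the map $f\mapsto q_f(0,t_n)$ is continuous on
$\mathcal S$ for locally uniform convergence. So there is $D_n$ such that, for
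$f\in\mathcal S$,
\[
 \sup_{|s|\le D_n}|f(s)-u_n(s,0)|\le\frac1{D_n}
 \quad\Longrightarrow\quad|q_f(0,t_n)-u_n(0,t_n)|\le1 .
\]
Choose points $s_1,s_2,\dots$ successively, so far apart that
\[
 |u_j(s+s_n-s_j,0)|\le2^{-j}/D_n\qquad\text{for }|s|\le D_n\text{ and }j\ne n .
\]
This is possible because each step imposes finitely many conditions on decaying
functions. The datum $q^0=\sum_ju_j(\cdot-s_j,0)$ and all its translates lie in
$\mathcal S$. Taking $f=q^0(\cdot+s_n)$ gives $|q(s_n,t_n)|\ge n\Gamma(t_n)$, which
is the first assertion.

In the proof of Theorem \ref{t7.1} we have $|\rho\hat f_2|\le CN_2(w)^c$ with an
absolute constant $c$. The second assertion therefore follows from the first,
applied to $\Gamma^c$.
\end{proof}

\end{document}
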